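\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{lmodern}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}

\title{A counterexample to the Hartshorne conjecture in characteristic $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hartshorne conjectured in 1974 that, over any algebraically closed field, a smooth subvariety of $\bP^n$ of dimension greater than $\frac23 n$ is a complete intersection. We disprove this statement by constructing, in characteristic $2$, a smooth ninefold in $\bP^{13}$ that is not a complete intersection, even set-theoretically.
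\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Subvarieties of small codimension}

Let $k$ be an algebraically closed field. Smooth subvarieties of small codimension in $\bP^n_k$ are hard to construct, other than by intersecting hypersurfaces. Hartshorne proposed the following explanation in \cite[p.~1017]{Hartshorne}, with no restriction on the characteristic of $k$.

\begin{conj}
\label{conjH}
A smooth subvariety of $\bP^n_k$ of dimension $>\frac23 n$ is a complete intersection.
\end{conj}

The inequality must be strict, because of the Grassmannian $G(2,5)\subset\bP^9$ and of the spinor tenfold $\Sigma\subset\bP^{15}$.

The conjecture is supported by Barth's theorem on the cohomology of such subvarieties \cite{Barth} and by Zak's theorem on their linear normality \cite{Zak}. It has been verified for varieties defined by few equations by Faltings \cite{Faltings} and, over $\bC$, for varieties defined by equations of low degree by Bertram, Ein and Lazarsfeld \cite{BEL} and by Ionescu and Russo \cite{IR}. In every characteristic, it holds when the degree is small compared with the dimension (see \cite{ESS} and the references therein). Fedorov \cite[Theorem A]{Fedorov} recently showed that it suffices for the degree to be less than the dimension.

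\subsection{Reasons for doubt}

Benoist and Voisin \cite{BV} proved that, over $\bC$, the conjecture would prevent the classes of smooth subvarieties from spanning the rational cohomology of large Grassmannians. They also proved that symplectic submanifolds always span it, and they regarded this contrast as evidence against the conjecture.

In positive characteristic, Frobenius gives rise to unexpected vector bundles of small rank. Tango \cite{Tango} found an indecomposable rank $2$ bundle on $\bP^5$ in characteristic $2$, and further bundles on $\bP^4$ and $\bP^5$ were found by Mohan Kumar \cite{Kumar} and by Mohan Kumar, Peterson and Rao \cite{KPR}. The zero loci of their sections all lie outside the range of Conjecture \ref{conjH}.

\subsection{The counterexample}

Our main result is the following.

\begin{thm}
\label{main}
Let $k$ be an algebraically closed field of characteristic $2$. There exists a smooth irreducible subvariety $Z\subset\bP^{13}_k$ of dimension $9$ which is not a complete intersection, even set-theoretically. In particular, Conjecture \ref{conjH} is false.
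\end{thm}

The variety $Z$ is defined by nine equations of very large degree. Theorem \ref{main} leaves the conjecture open in the other characteristics. It also leaves open the asymptotic version studied in \cite{BV}, where the codimension is fixed and $n$ is arbitrarily large.

\subsection{Strategy of the proof}

The spinor tenfold has codimension $4$ in a smooth quadric $Q^{14}\subset\bP^{15}$. In characteristic $2$, there is a finite purely inseparable morphism from $\bP^{13}$ onto a smooth hyperplane section of $Q^{14}$. (Its analogue $\bP^5\to Q^5$ is the source of Tango's bundle, see \cite{Faenzi}.) The inverse image of $\Sigma$ has codimension $4$ in $\bP^{13}$, but it is very singular. The whole difficulty is to replace this morphism with one that is transverse to $\Sigma$.

We use sixteen forms of unequal degrees, chosen so that the equations of $\Sigma$ remain homogeneous. The forms of high degree can then be modified by multiples of the forms of low degree. We show in Section \ref{sec1} that this produces a smooth inverse image, provided that the eight forms of low degree have sufficiently independent differentials.

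To achieve this independence, we write the equation of the quadric as
$$z^2+zw=X_1Y_1+\dots+X_7Y_7.$$
It is additive in $(z,Y_1,\dots,Y_7)$. In Section \ref{sec2}, we solve it by repeated extraction of square roots, and we perturb the solution by means of syzygies of low degree between $w,X_1,\dots,X_7$. These syzygies come from a system of partial fraction decompositions whose poles are in general position. We construct this system in Section \ref{sec3}, from the Pl\"ucker relations of the flag variety of a Kac--Moody algebra of rank $63$.

\section{Pulling back the spinor tenfold}
\label{sec1}

From now on, $k$ is algebraically closed of characteristic $2$, and $\bP:=\bP^{13}_k$. A \textit{form} is a homogeneous polynomial on $\bP$. When we evaluate or differentiate forms, we view them as functions on a standard affine chart. The value and the differential at a given point of a form of fixed positive degree can be prescribed arbitrarily.

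We will often use two elementary dimension counts. First, let $T\subset\bP$ be a constructible set, let $\Lambda$ be an affine space of parameters, and let $R\subset T\times\Lambda$ be constructible. If the fibers of $R\to T$ have codimension $\geq e$ in $\Lambda$, then the fiber of $R$ over a general point of $\Lambda$ has dimension $\leq\dim T-e$. Second, for $a\geq b$, the linear maps $k^a\to k^b$ that are not surjective form a subvariety of codimension $a-b+1$.

\subsection{Statement}

We will deduce Theorem \ref{main} from the next proposition, whose proof occupies Sections \ref{sec2} and \ref{sec3}.

\begin{prop}
\label{forms}
There exist integers $D\geq1$ and $m>7D$, and vectors of forms $X=(X_0,\dots,X_7)$ and $Y=(Y_0,\dots,Y_7)$, with
\begin{equation}
\label{quadric}
\deg X_a=m+aD,\qquad \deg Y_a=m-aD,\qquad \sum_{a=0}^7X_aY_a=0,
\end{equation}
that have the following properties.
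\begin{enumerate}[\upshape(i)]
\item The fifteen forms other than $X_7$ have no common zero in $\bP$.
\item The form $Y_0$ vanishes at every point where $X=0$.
\item The differential $dY$ has rank $7$ at every point where $Y=0$.
\item Consider a point where $X\neq0$ and $Y_4=\dots=Y_7=0$. If $dY_4,\dots,dY_7$ are linearly dependent at this point, then $X_0=\dots=X_3=Y_0=0$ there, and the only linear relation between these differentials, up to a scalar, is $\sum_{j=4}^7X_j\,dY_j=0$.
\end{enumerate}
\end{prop}

We fix such forms until the end of this section. Property (i) has the following consequence.
\begin{itemize}
\item[$(*)$] If all but $e$ of the fifteen forms in (i) vanish on a closed subset of $\bP$, then this subset has dimension $\leq e-1$.
\end{itemize}
The subscheme $S:=\{Y=0\}$ of $\bP$ is nonempty. As $X$ does not vanish on it, (\ref{quadric}) shows that it is locally defined by seven equations. By (iii), it is smooth of dimension $6$, with tangent spaces $\ker(dY)$.

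\subsection{Equations}

On $k^8$, with coordinates indexed by $0,\dots,7$, consider the quadratic form
$$q(x):=x_0x_7+x_1x_6+x_2x_5+x_3x_4.$$
For $y\in k^8$, we set $y^\perp:=\{x\in k^8\mid\sum_a x_ay_a=0\}$. Define a bilinear map $B=(B_0,\dots,B_7):k^8\times k^8\to k^8$ by
\begin{align*}
B_0&=x_0y_0+x_3y_3+x_5y_5+x_6y_6, & B_7&=x_1y_1+x_2y_2+x_4y_4+x_7y_7,\\
B_1&=x_1y_0+x_3y_2+x_5y_4+x_7y_6, & B_6&=x_0y_1+x_2y_3+x_4y_5+x_6y_7,\\
B_2&=x_2y_0+x_3y_1+x_6y_4+x_7y_5, & B_5&=x_0y_2+x_1y_3+x_4y_6+x_5y_7,\\
B_3&=x_4y_0+x_5y_1+x_6y_2+x_7y_3, & B_4&=x_0y_4+x_1y_5+x_2y_6+x_3y_7.
\end{align*}
The subscheme $\widehat\Sigma\subset\bA^{16}$ defined by $q(x)=q(y)=0$ and $B(x,y)=0$ is the cone over the spinor tenfold. It is invariant under the exchange of $x$ and $y$. The only other facts that we need about it are contained in the next classical lemma.

\begin{lem}
\label{spinor}
If $y\neq0$ and $q(y)=0$, then $K(y):=\{x\mid B(x,y)=0\}$ is a subspace of dimension $4$ of $y^\perp$. The scheme $\widehat\Sigma\cap\{y\neq0\}$ is the total space of the vector bundle $K$ over the smooth variety $\{y\neq 0,\ q(y)=0\}$.
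\end{lem}

\begin{proof}
Write the indices in base $2$, and let $\oplus$ denote addition without carry. The four lines above split the sums $\sum_ax_ay_{a\oplus c}$, for $c=0,1,2,4$, into two halves. The indices $a$ are separated according to the parity of their sum of digits if $c=0$, and according to their digit of value $c$ otherwise.

The coefficient of $x_ax_b$ in $q(B(x,y))$ is therefore $\sum y_{a\oplus c}\,y_{b\oplus c}$, the sum being over those $c$ whose line separates $a$ from $b$. If $a=b$, there are none. If $a\oplus b$ has one or two nonzero digits, there are two, and the two terms cancel. If $a\oplus b=7$, all four occur and the sum is $q(y)$. Thus
\begin{equation}
\label{norm}
q(B(x,y))=q(x)q(y).
\end{equation}

If $q(y)=0$, the image of $B(-,y)$ is totally isotropic by (\ref{norm}), so this map has rank $\leq4$. Its minor corresponding to $B_0,B_1,B_2,B_3$ and to $x_0,x_1,x_2,x_4$ is $y_0^4$. The substitution $a\mapsto a\oplus b$ in all indices permutes the eight forms, so each $y_b^4$ is a minor as well. Hence the rank is $4$ if moreover $y\neq 0$. As $B_0+B_7=\sum x_ay_a$, one has $K(y)\subset y^\perp$.

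It follows that the equations $q(y)=0$ and $B(x,y)=0$ define, over $\{y\neq0\}$, the total space of $K$, which is reduced. It remains to see that $q(x)$ vanishes at its points. This holds because $B(x,-)$ is injective when $q(x)\neq0$, by (\ref{norm}).
\end{proof}

We view $X$ and $Y$ as columns. Let $\alpha$ be a lower unitriangular $8\times8$ matrix whose entry $\alpha_{ab}$ is a form of degree $(a-b)D$ for $a>b$. Then $\beta:={}^t\alpha^{-1}$ is upper unitriangular, and $\beta_{ab}$ is a form of degree $(b-a)D$ for $a<b$. The map $\alpha\mapsto\beta$ is an isomorphism between the two affine spaces of such matrices. Let also $\Phi$ be an alternating $8\times 8$ matrix whose entry $\Phi_{ab}$ is a form of degree $(a+b)D$ for $a\neq b$. Set
$$X':=\alpha X,\qquad Y':=\beta Y,\qquad X'':=X'+\Phi Y'.$$
The pairs $(X',Y')$ and $(X'',Y')$ again satisfy (\ref{quadric}), and vanish nowhere on $\bP$. Our choice of degrees makes the equations
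\begin{equation}
\label{defZ}
q(X'')=0,\qquad q(Y')=0,\qquad B(X'',Y')=0
\end{equation}
homogeneous. We let $Z\subset\bP$ be the subscheme that they define. Two of these ten equations coincide, by (\ref{quadric}).

\subsection{Smoothness}

We first choose $\alpha$, and then $\Phi$.

\begin{lem}
\label{alpha}
For general $\alpha$, the following two sets have dimension $\leq2$:
\begin{enumerate}[\upshape(a)]
\item the set $\Theta_1$ of points of $S$ where $q(X')|_S$ and its differential both vanish;
\item the set $\Theta_2$ of points of $\bP\setminus S$ where $q(Y')$ and its differential both vanish.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The subset $\{X_0=\dots=X_3=0\}$ of $S$ has dimension $\leq2$ by $(*)$. Let $P\in S$ lie outside it, and let $a\leq3$ be the smallest index with $X_a(P)\neq0$. Then $X'_a(P)=X_a(P)$. The function $q(X')$ is affine in the entry $\alpha_{7-a,a}$, with coefficient $X_aX'_a$, which is invertible at $P$. When this entry varies, the $1$-jet of $q(X')|_S$ at $P$ is thus arbitrary. The condition $P\in\Theta_1$ therefore has codimension $7>\dim S$.

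(b) Let $P\in\bP\setminus S$, and let $b$ be the largest index with $Y_b(P)\neq0$. Then $Y'_b(P)=Y_b(P)$, and $Y'_j(P)=0$ for $j>b$. If $b\geq4$, we argue as in (a) with the entry $\beta_{7-b,b}$. The condition $P\in\Theta_2$ has codimension $14$, so $\Theta_2$ contains no such point.

Assume now that $b\leq3$. The points where in addition $X=0$ form a set of dimension $\leq2$, by Proposition \ref{forms} (ii) and $(*)$. So we may assume that $X(P)\neq0$. At $P$, one has
$$d\big(q(Y')\big)=\sum_{j=4}^7\kappa_j\,dY_j,\qquad\text{where}\quad\kappa_j:=\sum_{i=4}^jY'_{7-i}(P)\,\beta_{ij}(P).$$
Note that $\kappa_j=0$ for $j<7-b$ and that $\kappa_{7-b}=Y_b(P)\neq0$. For $j>7-b$, the scalar $\kappa_j$ is the sum of $Y_b(P)\beta_{7-b,j}(P)$ and of terms that do not involve the row of index $7-b$ of $\beta$. These last $b$ scalars can therefore be prescribed arbitrarily.

Suppose that $P\in\Theta_2$. By Proposition \ref{forms} (iv), the forms $X_0,\dots,X_3,Y_0$ vanish at $P$, and $(\kappa_4,\dots,\kappa_7)$ is proportional to $(X_4,\dots,X_7)(P)$. On the one hand, this forces $P$ to lie in
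$$\{X_0=\dots=X_{6-b}=0,\quad Y_0=0,\quad Y_{b+1}=\dots=Y_7=0\},$$
which has dimension $\leq2b-1$ by $(*)$. On the other hand, it determines all the $\kappa_j$, which is a condition of codimension $b$ on $\beta$. For general $\beta$, these points of $\Theta_2$ thus form a set of dimension $\leq b-1\leq2$.
\end{proof}

\begin{lem}
\label{smooth}
Let $\alpha$ be as in Lemma \ref{alpha}. For general $\Phi$, the scheme $Z$ is smooth of dimension $9$ at each of its points.
\end{lem}

\begin{proof}
We first work outside $S$. Let $M$ be the hypersurface $\{q(Y')=0\}$ of $\bP\setminus S$. Its singular locus is $\Theta_2$. By Lemma \ref{spinor}, the scheme $Z\setminus S$ is the zero scheme of the section induced by $X''$ of the rank $3$ bundle $(Y')^\perp/K(Y')$ on $M$.

Fix $P\in M$ and an index $b$ with $Y'_b(P)\neq0$. The seven coordinates of index $a\neq b$ trivialize $(Y')^\perp$ near $P$. By varying the entries $\Phi_{ab}=\Phi_{ba}$, we can give arbitrary $1$-jets at $P$ to the seven functions $X''_a$, and hence to our section. Its vanishing at $P$ is thus a condition of codimension $3>\dim\Theta_2$. If $P\notin\Theta_2$, its vanishing without being transverse is a condition of codimension $3+10>\dim M$. Hence $Z\setminus S$ is smooth of dimension $9$ for general $\Phi$.

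Now let $P\in Z\cap S$, and set $x:=X'(P)=X''(P)$. Then $x\neq0$ and $q(x)=0$. By Lemma \ref{spinor}, with the roles of $x$ and $y$ exchanged, $Z$ is defined near $P$ by four equations. It therefore suffices to ensure that $\dim T_PZ\leq9$.

By Proposition \ref{forms} (iii) and (\ref{quadric}), the differential $dY'$ maps $T_P\bP$ onto $x^\perp$, with kernel $T_PS$. The differential at $P$ of $B(X'',Y')$ is $B(x,dY')$. Its kernel is the subspace $T:=(dY')^{-1}(K(x))$, of dimension $10$. Writing $\bar x:=(x_7,\dots,x_0)$, we also have at $P$
\begin{equation}
\label{dq}
d\big(q(X'')\big)=d\big(q(X')\big)+{}^t\bar x\,\Phi(P)\,dY'.
\end{equation}
If $\dim T_PZ>9$, the linear form (\ref{dq}) vanishes on $T$. Restricting it to $T_PS$ shows that $P\in\Theta_1$. In addition, the restriction of the linear form ${}^t\bar x\,\Phi(P)$ to $K(x)$ must take a prescribed value, independent of $\Phi$. As $\Phi(P)$ runs through the alternating matrices, ${}^t\bar x\,\Phi(P)$ runs through all the linear forms that vanish on $\bar x$. Since $\dim K(x)=4$, we get a condition of codimension $\geq3$ on $\Phi$. As $\dim\Theta_1\leq2$, no such point $P$ exists for general $\Phi$.
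\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $Z$ be as in Lemma \ref{smooth}. It contains the closed subsets
$$Z_1:=S\cap\{q(X')=0\}\qquad\text{and}\qquad Z_2:=\{X''=0,\ q(Y')=0\}.$$
They are disjoint, because $(X'',Y')$ vanishes nowhere. One has $\dim Z_1\geq5$ as $\dim S=6$, and $\dim Z_2\geq4$ as $Z_2$ is defined by nine equations. In particular $Z$ is nonempty. It is irreducible, because it is smooth and any two ninefolds in $\bP^{13}$ meet.

Assume that $Z$ is set-theoretically the intersection of four hypersurfaces, and fix an odd prime $\ell$. Then $U:=\bP\setminus Z$ is covered by four affine open subsets. Artin's vanishing theorem \cite[Theorem VI.7.2]{Milne} and the Mayer--Vietoris sequence show that $H^i(U,\Q_\ell)=0$ for $i>16$. By Poincar\'e duality, $H^9_c(U,\Q_\ell)=0$. Hence $H^8(Z,\Q_\ell)$ is spanned by the fourth power of the hyperplane class. The class of a fivefold contained in $Z_1$ is then a nonzero multiple of this power, so its intersection number with a fourfold contained in $Z_2$ is nonzero. This contradicts the fact that $Z_1\cap Z_2=\varnothing$. \qed

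\section{Construction of maps to the quadric}
\label{sec2}

\subsection{Partial fractions}

Set $J:=\{1,\dots,7\}$ and $I:=J\times\{0,\dots,7\}$. For $a\in J$, we let $I_a:=\{a\}\times\{0,\dots,7\}$. A \textit{rational form} of degree $e$ is a quotient of two forms, where the degree of the numerator minus that of the denominator equals $e$.

\begin{prop}
\label{fractions}
There exist nonzero forms $\Delta_1,\dots,\Delta_7$, and rational forms $\sigma_j$, $\rho_i$, $\tau_{ij}$, $\upsilon_{ij}$ for $i\in I$ and $j\in J$, such that the following holds for all $a,j\in J$ and $i\in I_a$.
\begin{enumerate}[\upshape(i)]
\item The subset $\{\Delta_1=\dots=\Delta_7=0\}$ of $\bP$ has codimension $\geq7$.
\item The degrees of $\sigma_j$, $\rho_i$, $\tau_{ij}$, $\upsilon_{ij}$ are $-j$, $-a-1$, $-a-j-1$, $-a-j-1$, and
$$\rho_i\sigma_j=\tau_{ij}+\upsilon_{ij}.$$
\item The products $\Delta_a\rho_i$, $\Delta_a\tau_{ij}$, $\Delta_j\sigma_j$, $\Delta_j\upsilon_{ij}$ are forms.
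\item At every point where $\Delta_a\neq0$, one has $\sigma_a\neq0$, and the eight vectors $(\rho_i,\tau_{i1},\dots,\tau_{i7})$ with $i\in I_a$ form a basis of $k^8$.
\end{enumerate}
\end{prop}

This will be proven in Section \ref{sec3}. In the rest of this section, we deduce Proposition \ref{forms} from it.

\subsection{A first solution}

The form $\Delta_j\sigma_j$ is nonzero and $\sigma_j$ has negative degree, so $\Delta_j$ has positive degree. By (i), any $r$ of the $\Delta_j$ therefore vanish simultaneously in codimension $r$.

Set $D:=2^7$, fix a large integer $d$, and set $m:=Dd$. For $j\in J$, let
$$G_j:=\Delta_j^{D+2}E_j,$$
where $E_j$ is a general form of the (positive) degree for which $\deg G_j=d+j$. The set
$$C:=\{G_1=\dots=G_7=0\}$$
has dimension $6$. We can thus choose forms $H_j$ of degree $d-j$, for $j\in J$, with no common zero on $C$. By (iii) and (iv), the product $W_j:=\sigma_jG_j$ is a form of degree $d$, which is divisible by $\Delta_j^{D+1}E_j$ and has the same zeros as $G_j$. We define
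$$X_j:=G_j^D,\qquad w_j:=W_j^D=\sigma_j^DX_j,\qquad w:=\sum_{j\in J}w_j.$$
These forms are now fixed. We look for forms $z$ of degree $m$ and $Y_j$ of degree $m-jD$ such that
\begin{equation}
\label{additive}
z^2+zw=\sum_{j\in J}X_jY_j.
\end{equation}

For every nonempty sequence $\mathbf j=(j_1,\dots,j_s)$ of distinct elements of $J$, set
$$z_{\mathbf j}:=(G_{j_1}H_{j_1})^{2^{7-s}}\prod_{u=2}^sW_{j_u}^{2^{6-s+u}}.$$
This is a form of degree $m$. One has
\begin{equation}
\label{squares}
z_{(j)}^2=X_jH_j^D,\qquad\text{and}\qquad z_{(\mathbf j,j)}^2=z_{\mathbf j}\,w_j\quad\text{if }j\notin\mathbf j.
\end{equation}
If $j\in\mathbf j$, then $z_{\mathbf j}$ is divisible by $\Delta_j^{D+1}E_j$. In this case $\sigma_j^Dz_{\mathbf j}$ is a form divisible by $\Delta_jE_j$, so it vanishes on $C$. Set
$$z^0:=\sum_{\mathbf j}z_{\mathbf j},\qquad Y_j^0:=H_j^D+\sigma_j^D\sum_{\mathbf j\ni j}z_{\mathbf j}.$$
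By (\ref{squares}), the terms $z_{\mathbf j}w_j$ with $j\notin\mathbf j$ occur both in $(z^0)^2$ and in $z^0w$, and they cancel in the sum. What remains is
$$(z^0)^2+z^0w=\sum_{j}X_jH_j^D+\sum_j\sum_{\mathbf j\ni j}z_{\mathbf j}w_j=\sum_jX_jY^0_j.$$
We have found a solution of (\ref{additive}), and $Y_j^0=H_j^D$ at every point of $C$.

\subsection{Perturbing the solution}

For $a,j\in J$ and $i\in I_a$, set
$$\zeta_i:=\rho_i^DX_a,\qquad\theta_i:=\rho_i^{2D}X_a,\qquad\eta_{ij}:=\tau_{ij}^DX_a+\delta_{aj}\sum_{b\in J}\upsilon_{ib}^DX_b,$$
where $\delta_{aj}$ is the Kronecker symbol. By Proposition \ref{fractions} (iii), these are forms that vanish on $C$. Their degrees are $m-D$, $m-(a+2)D$ and $m-(j+1)D$. Raising the identity in Proposition \ref{fractions} (ii) to the power $D$, we get the first of the two relations
\begin{equation}
\label{syzygy}
w\,\zeta_i=\sum_{j\in J}X_j\eta_{ij},\qquad\zeta_i^2=X_a\theta_i.
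\end{equation}
The second is clear.

Let $\Lambda$ be the vector space of families $\lambda=(\lambda_i)_{i\in I}$ of forms of degree $D$. By (\ref{syzygy}), for every $\lambda\in\Lambda$, the forms
\begin{equation}
\label{family}
z:=z^0+\sum_{i\in I}\lambda_i\zeta_i,\qquad Y_j:=Y_j^0+\sum_{i\in I}\lambda_i\eta_{ij}+\sum_{i\in I_j}\lambda_i^2\theta_i
\end{equation}
have the required degrees and satisfy (\ref{additive}). We complete them by setting
$$X_0:=z+w,\qquad Y_0:=z,$$
so that (\ref{quadric}) holds. For $P\notin C$, consider the hyperplane
$$\Pi_P:=\Big\{y\in k^8\ \Big|\ w(P)\,y_0+\sum_{j\in J}X_j(P)\,y_j=0\Big\},$$
which does not depend on $\lambda$.

\begin{lem}
\label{free}
Let $P\in\bP\setminus C$. The vectors $(\zeta_i,\eta_{i1},\dots,\eta_{i7})(P)$, for $i\in I$, span $\Pi_P$. When the values $\lambda_i(P)$ are fixed, the differential $dY$ at $P$ is an affine function of the differentials $d\lambda_i$ at $P$, whose image is $\operatorname{Hom}(T_P\bP,\Pi_P)$.
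\end{lem}

\begin{proof}
These vectors lie in $\Pi_P$ by (\ref{syzygy}). Choose $a\in J$ with $X_a(P)\neq0$, so that $\Delta_a(P)\neq0$. Forgetting the coordinate of index $a$ is an isomorphism $\Pi_P\to k^7$. It sends the vectors indexed by $I_a$ to $X_a(P)\cdot(\rho_i^D,(\tau_{ij}^D)_{j\neq a})(P)$, and these span $k^7$ by Proposition \ref{fractions} (iv). This proves the first assertion.

The forms $w$ and $X_j$, for $j\in J$, are squares. Differentiating (\ref{additive}) thus shows that $dY$ takes values in $\Pi_P$. The second assertion now follows from the first and from (\ref{family}).
\end{proof}

\subsection{Proof of Proposition \ref{forms}}

We show that the forms above have the required properties for general $\lambda$.

At a point of $C$, one has $w=0$, hence $z=0$ by (\ref{additive}), and $Y_j=H_j^D$ for $j\in J$. It follows that $\{X=0\}=C$, that (ii) holds, and that $Y$ does not vanish on $C$. Suppose that the fifteen forms other than $X_7$ vanish at some point. Then $w=X_0+Y_0$ and $w_1,\dots,w_6$ vanish there, hence so do $w_7$ and $X_7$. This point would then be a zero of $Y$ on $C$. So (i) holds. In particular, $(*)$ is valid for every $\lambda$.

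To prove (iii) and (iv), we show that the pairs $(P,\lambda)\in(\bP\setminus C)\times\Lambda$ at which one of them fails form a set of codimension $\geq14$. In each of the three cases below, we first impose the vanishing of some forms at $P$, which is a condition on $P$ and on the values $\lambda_i(P)$. We then impose a rank condition on $dY$. By Lemma \ref{free}, the two codimensions add up.

\smallskip
1) The pairs such that $Y(P)=0$ have codimension $\geq7$, by $(*)$. The condition that $dY:T_P\bP\to\Pi_P$ is not surjective has codimension $13-7+1=7$. This proves (iii).

\smallskip
2) Assume that $(w,X_1,X_2,X_3)(P)\neq0$. Then the projection $\Pi_P\to k^4$ to the last four coordinates is surjective. By Lemma \ref{free} and (\ref{family}), the map $\lambda\mapsto(Y_4,\dots,Y_7)(P)$ has everywhere surjective differential, so its vanishing is a condition of codimension $4$. The condition that $dY_4,\dots,dY_7$ are dependent has codimension $10$.

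\smallskip
3) Consider finally the pairs such that $w,X_1,X_2,X_3$ and $Y_4,\dots,Y_7$ all vanish at $P$. By (\ref{additive}), the forms $X_0$ and $Y_0$ vanish at $P$ too. These pairs have codimension $\geq8$, by $(*)$. The image of the projection $\Pi_P\to k^4$ is now the hyperplane $\sum_{j\geq4}X_j(P)y_j=0$. The condition that $(dY_4,\dots,dY_7)$ does not map onto it has codimension $11$.

\smallskip
Cases 2) and 3) together prove (iv). \qed

\section{Construction of partial fraction identities}
\label{sec3}

It remains to prove Proposition \ref{fractions}. The functions that we use are generalized minors in the sense of Fomin and Zelevinsky \cite{FZ}, and Lemma \ref{plucker} is one of the quadratic equations of the flag varieties of Peterson and Kac \cite{PK}. The idea of gaining general position through a long chain of generic steps is inspired by the generic linkage of Huneke and Ulrich \cite{HU}.

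\subsection{A Kac--Moody algebra}

Consider the complete bipartite graph with vertex set $N:=I\sqcup J$, in which each element of $I$ is adjacent to each element of $J$. We write $n\sim n'$ for adjacent vertices. For $a\in J$, we say that the vertices in $\{a\}\cup I_a$ have \textit{color} $a$.

Let $\mathfrak g$ be the Kac--Moody algebra over $\Q$ whose Cartan matrix has entries $2$ on the diagonal, $-1$ for adjacent vertices, and $0$ elsewhere. We denote by $e_n,f_n$ its Chevalley generators, by $\alpha_n$ its simple roots, by $s_n$ the simple reflections and by $\omega_n$ fundamental weights. Let $V_n$ be the irreducible module with highest weight $\omega_n$ and highest weight vector $v_n$. It is integrable. One has $f_n^2v_n=0$, and $f_{n'}v_n=0$ for $n'\neq n$. We will use the following theorem, valid because the Cartan matrix is symmetric: an integrable highest weight module is irreducible and, as a module over $[\mathfrak g,\mathfrak g]$, it depends only on the values of its highest weight on the simple coroots \cite[\S9.10 and Corollary 10.4]{Kac}.

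Let $L_n\subset V_n$ be the $\Z$-span of the vectors obtained from $v_n$ by applying monomials in the divided powers of the $f_{n'}$. It is graded by the weights. It is stable under the divided powers of the $e_{n'}$, by the usual commutation formula in $\mathfrak{sl}_2$. Its components of weights $\omega_n$, $\omega_n-\alpha_n$ and $\omega_n-\alpha_n-\alpha_{n'}$, for $n'\sim n$, are free of rank $1$, with bases $v_n$, $f_nv_n$ and $f_{n'}f_nv_n$.

For a commutative ring $A$, let $G(A)$ be the group of automorphisms of $\bigoplus_nL_n\otimes A$ generated by the operators $\exp(ce_n)$ and $\exp(cf_n)$, for $n\in N$ and $c\in A$. For $g\in G(A)$, we define elements $\xi_n(g)$, $r_n(g)$ and $t_{nn'}(g)$ of $A$ by
$$gv_n=\xi_n\,v_n+r_n\,f_nv_n+\sum_{n'\sim n}t_{nn'}\,f_{n'}f_nv_n+(\text{terms of other weights}).$$

\begin{lem}
\label{plucker}
If $A$ is torsion-free, then $r_ir_j=t_{ij}\,\xi_j+\xi_i\,t_{ji}$ on $G(A)$, for all $i\in I$ and $j\in J$.
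\end{lem}

\begin{proof}
We may assume that $A$ is a $\Q$-algebra. The vector $gv_i\otimes gv_j$ lies in the submodule generated by $v_i\otimes v_j$. In weight $\omega_i+\omega_j-\alpha_i-\alpha_j$, this submodule is spanned by
\begin{align*}
f_jf_i(v_i\otimes v_j)&=f_jf_iv_i\otimes v_j+f_iv_i\otimes f_jv_j,\\
f_if_j(v_i\otimes v_j)&=v_i\otimes f_if_jv_j+f_iv_i\otimes f_jv_j.
\end{align*}
So the coefficient of $f_iv_i\otimes f_jv_j$ in $gv_i\otimes gv_j$ is the sum of the coefficients of $f_jf_iv_i\otimes v_j$ and of $v_i\otimes f_if_jv_j$.
\end{proof}

For $a\in J$, define a function on $G(A)$ by
\begin{equation}
\label{Delta}
\Delta_a:=\xi_a\,r_a\cdot\prod_{i\in I_a}\xi_i\cdot\det\big(r_i,t_{i1},\dots,t_{i7}\big)_{i\in I_a},
\end{equation}
and set $\Delta:=\Delta_1\cdots\Delta_7$. Observe that $\Delta_a(g)$ depends only on the vectors $gv_n$ with $n$ of color $a$, and that it is a homogeneous polynomial of degree $2$ in each of them.

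\begin{lem}
\label{gstar}
There exists $g_*\in G(\Z)$ such that $\Delta(g_*)=1$.
\end{lem}

\begin{proof}
Write $y_n:=\exp(f_n)$. For $a,j\in J$, the commutator $y_j\,y_{(a,j)}\,y_j^{-1}y_{(a,j)}^{-1}$ equals $1+[f_j,f_{(a,j)}]$ up to terms of degree $\geq3$ in the $f_n$. Set
$$g_*:=\prod_{a\in J}y_{(a,0)}\cdot\prod_{a,j\in J}y_j\,y_{(a,j)}\,y_j^{-1}y_{(a,j)}^{-1}\cdot\prod_{j\in J}y_j.$$
Then $\xi_n(g_*)=1$ for all $n$, and $r_j(g_*)=1$ for $j\in J$. Up to terms of degree $\geq3$, one has $g_*v_i=v_i+f_iv_i$ if $i=(a,0)$, and $g_*v_i=v_i+f_jf_iv_i$ if $i=(a,j)$ with $j\in J$. The matrices in (\ref{Delta}) are therefore identity matrices.
\end{proof}

\subsection{Long products}

The operator $\bar s_n:=\exp(-e_n)\exp(f_n)\exp(-e_n)$ sends vectors of weight $\mu$ to vectors of weight $s_n\mu$ (see \cite[Lemma 3.8]{Kac}). Set $u_n(c):=\exp(ce_n)\,\bar s_n$. A direct computation gives
\begin{equation}
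\label{step}
u_n(c)\,v_n=c\,v_n+f_nv_n,\qquad u_n(c)\,v_{n'}=v_{n'}\quad\text{for }n'\neq n.
\end{equation}
Let $n_1,n_2,\dots$ be the periodic sequence that lists the elements of $J$, then those of $I$, then those of $J$ again, and so on. We consider the products
$$g_s:=u_{n_1}(c_1)\cdots u_{n_s}(c_s)\in G(\Z[c_1,\dots,c_s]).$$

\begin{lem}
\label{recover}
For every $s\geq0$, there exists $s'>s$ with the following property. For any algebraically closed field $\Omega$ of characteristic $2$, and any specialization of $c_1,\dots,c_s$ to elements of $\Omega$, the polynomial $\Delta(g_{s'})\in\Omega[c_{s+1},\dots,c_{s'}]$ is nonzero.
\end{lem}

\begin{proof}
Let $A$ be the ring of Witt vectors of $\Omega$. It is a discrete valuation ring with residue field $\Omega$, and its fraction field $F$ has characteristic $0$. Lift the values of $c_1,\dots,c_s$ to $A$, and let $g\in G(A)$ be the resulting value of $g_s$. We will find $c_{s+1},\dots,c_{s'}\in A$ such that $\Delta(g_{s'})$ is a unit.

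The element $g^{-1}g_*$ is a product of operators $\exp(ce_n)$ and $\exp(cf_n)$, whose number and types depend only on $s$. Every vertex occurs infinitely often in our sequence. Hence, for some $s'>s$ depending only on $s$, we can write
$$g^{-1}g_*=p_{s+1}\cdots p_{s'},\qquad p_l=\exp(a_le_{n_l})\exp(b_lf_{n_l}),\qquad a_l,b_l\in A.$$
By Lemma \ref{gstar}, the expression $\Delta(g\,p_{s+1}\cdots p_{s'})$, viewed as a polynomial in the $a_l$ and the $b_l$, has nonzero reduction to $\Omega$. As $\Omega$ is infinite, we may choose new values of the $a_l$ and $b_l$ in $A$ for which this expression and all the $b_l$ are units.

Let $\mathcal B\subset G(A)$ be the subgroup that stabilizes all the lines $Fv_n$. It multiplies each $v_n$ by units of $A$. We claim that, for all $\gamma\in\mathcal B$ and all $l$, there exists $c\in A$ such that
\begin{equation}
\label{claim}
\gamma\,p_l\in u_{n_l}(c)\,\mathcal B.
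\end{equation}
Applying this claim repeatedly, we can write $g\,p_{s+1}\cdots p_{s'}=g_{s'}\gamma'$ with $\gamma'\in\mathcal B$, for suitable $c_{s+1},\dots,c_{s'}\in A$. As $\Delta$ is homogeneous in each of the vectors on which it depends, $\Delta(g_{s'})$ is then a unit, and the lemma follows.

To prove the claim, set $n:=n_l$. The vectors
$$v_n\wedge f_nv_n\in\textstyle\bigwedge^2V_n\qquad\text{and}\qquad\bigotimes_{n'\sim n}v_{n'}\in\bigotimes_{n'\sim n}V_{n'}$$
are highest weight vectors in integrable modules. Their weights $2\omega_n-\alpha_n$ and $\sum_{n'\sim n}\omega_{n'}$ agree on the simple coroots. The $[\mathfrak g,\mathfrak g]$-modules that they generate are thus isomorphic, by an isomorphism that matches the two vectors. After extension of scalars to $F$, this isomorphism commutes with $G(A)$. Since $\gamma$ stabilizes the line spanned by the second vector, it stabilizes the plane $Fv_n\oplus Ff_nv_n$.

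It follows that $\gamma$ acts on $Av_n\oplus Af_nv_n$ by an invertible triangular matrix. As $p_lv_n=(1+a_lb_l)v_n+b_lf_nv_n$ and $b_l$ is a unit, $\gamma p_lv_n$ is a multiple of $cv_n+f_nv_n$ for some $c\in A$. Moreover $p_l$ fixes $v_{n'}$ for $n'\neq n$. By (\ref{step}), the element $u_n(c)^{-1}\gamma p_l$ belongs to $\mathcal B$. This proves (\ref{claim}).
\end{proof}

Choose integers $0=l_0<l_1<\dots<l_7=L$ such that the conclusion of Lemma \ref{recover} holds for each pair $(s,s')=(l_{e-1},l_e)$.

\begin{lem}
\label{codim}
The common zero locus of $\Delta_1(g_L),\dots,\Delta_7(g_L)$ in $\bA^L_k$ has codimension $\geq7$.
\end{lem}

\begin{proof}
Let $\Gamma$ be an irreducible component of this locus, and view $c_1,\dots,c_L$ as elements of an algebraic closure $\Omega$ of $k(\Gamma)$. Call an index $s$ \textit{special} if $c_s$ is algebraic over $k(c_1,\dots,c_{s-1})$. The number of special indices is the codimension of $\Gamma$. Assume that it is at most $6$.

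Then one of the seven intervals $(l_{e-1},l_e]$ contains no special index. By Lemma \ref{recover}, one has $\Delta_a(g_{l_e})\neq0$ in $\Omega$ for all $a\in J$. Fix $a$. As $\Delta_a(g_L)=0$, there is an index $s$ with $\Delta_a(g_{s-1})\neq0$ and $\Delta_a(g_s)=0$. By (\ref{step}), the only vector that changes at this step is
$$g_sv_{n_s}=c_s\,g_{s-1}v_{n_s}+g_{s-1}f_{n_s}v_{n_s}.$$
So $n_s$ has color $a$, and $\Delta_a(g_s)$ is a quadratic polynomial in $c_s$ over $k(c_1,\dots,c_{s-1})$, with leading coefficient $\Delta_a(g_{s-1})\neq0$. Thus $s$ is special. We have found a special index of each of the seven colors, which is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{fractions}}

We first define a grading on $\Z[c_1,\dots,c_L]$. Consider the roots $\beta_l:=s_{n_1}\cdots s_{n_{l-1}}(\alpha_{n_l})$. We claim that they are positive.

The sequence $(n_l)$ consists of successive rounds, each of which lists one side of the graph. Let $\pi$ be the product of the reflections in some initial set of complete rounds. By symmetry, the height of $\pi(\alpha_n)$ depends only on the side of $n$. Call it $h$ on the side listed by the next round, and $h'$ on the other side. Vertices on the same side are not adjacent, so the roots $\beta_l$ of the next round have height $h$. That round replaces $(h,h')$ with $(h'+rh,-h)$, where $r\in\{7,56\}$ is its length. The inequalities $h>0$ and $h+h'\geq0$ hold initially, when $h=h'=1$, and they are preserved. This proves the claim.

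Let $\nu$ be the linear form on the root lattice such that $\nu(\alpha_j)=j$ for $j\in J$ and $\nu(\alpha_i)=a+1$ for $i\in I_a$. Give $c_l$ the degree $\nu(\beta_l)>0$, and set $\pi_L:=s_{n_1}\cdots s_{n_L}$. The coefficient of a monomial $\prod c_l^{m_l}$ in $g_Lv_n$ has weight $\pi_L(\omega_n)+\sum m_l\beta_l$. The component of weight $\mu$ of $g_Lv_n$ is therefore homogeneous of degree $\nu(\mu-\pi_L(\omega_n))$. Evaluated at $g_L$, the functions $\xi_n$, $r_n$, $t_{nn'}$ and $\Delta_a$ are thus homogeneous polynomials, with
\begin{equation}
\label{degrees}
\deg r_n=\deg\xi_n-\nu(\alpha_n),\qquad\deg t_{nn'}=\deg\xi_n-\nu(\alpha_n)-\nu(\alpha_{n'}).
\end{equation}

Now substitute for each $c_l$ a general form of degree $\nu(\beta_l)$ on $\bP$. The above polynomials become forms, which we denote by the same letters. At each point of $\bP$, the values of the forms $c_l$ can be prescribed arbitrarily, so (i) follows from Lemma \ref{codim}. The polynomial $\Delta(g_L)$ is nonzero over $k$, by Lemma \ref{recover} applied to $(l_6,l_7)$. So the forms $\Delta_a$, and hence the forms $\xi_n$, are nonzero. For $i\in I$ and $j\in J$, we set
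$$\rho_i:=\frac{r_i}{\xi_i},\qquad\tau_{ij}:=\frac{t_{ij}}{\xi_i},\qquad\sigma_j:=\frac{r_j}{\xi_j},\qquad\upsilon_{ij}:=\frac{t_{ji}}{\xi_j}.$$
Property (ii) follows from (\ref{degrees}) and from Lemma \ref{plucker}, applied over $\Z[c_1,\dots,c_L]$. Properties (iii) and (iv) follow from the definition (\ref{Delta}) of $\Delta_a$. This proves Proposition \ref{fractions}, and completes the proof of Theorem \ref{main}. \qed

\begin{thebibliography}{KPR02}

\bibitem[Bar70]{Barth}
W.~Barth, \textit{Transplanting cohomology classes in complex-projective space}, Amer. J. Math. \textbf{92} (1970), 951--967.

\bibitem[BV24]{BV}
O.~Benoist and C.~Voisin, \textit{On the smoothability problem with rational coefficients}, arXiv:2405.12620.

\bibitem[BEL91]{BEL}
A.~Bertram, L.~Ein and R.~Lazarsfeld, \textit{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. \textbf{4} (1991), 587--602.

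\bibitem[ESS18]{ESS}
D.~Erman, S.~V~Sam and A.~Snowden, \textit{Strength and Hartshorne's Conjecture in high degree}, arXiv:1804.09730.

\bibitem[Fae04]{Faenzi}
D.~Faenzi, \textit{A geometric construction of Tango bundle on $\bP^5$}, Kodai Math. J. \textbf{27} (2004), 1--6.

\bibitem[Fal81]{Faltings}
G.~Faltings, \textit{Ein Kriterium f\"ur vollst\"andige Durchschnitte}, Invent. Math. \textbf{62} (1981), 393--401.

\bibitem[Fed26]{Fedorov}
T.~Fedorov, \textit{On projective varieties of degree less than their dimension}, arXiv:2612.15357.

\bibitem[FZ99]{FZ}
S.~Fomin and A.~Zelevinsky, \textit{Double Bruhat cells and total positivity}, J. Amer. Math. Soc. \textbf{12} (1999), 335--380.

\bibitem[Har74]{Hartshorne}
R.~Hartshorne, \textit{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. \textbf{80} (1974), 1017--1032.

\bibitem[HU87]{HU}
C.~Huneke and B.~Ulrich, \textit{The structure of linkage}, Ann. of Math. (2) \textbf{126} (1987), 277--334.

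\bibitem[IR13]{IR}
P.~Ionescu and F.~Russo, \textit{Manifolds covered by lines and the Hartshorne conjecture for quadratic manifolds}, Amer. J. Math. \textbf{135} (2013), 349--360.

\bibitem[Kac90]{Kac}
V.~G.~Kac, \textit{Infinite-dimensional Lie algebras}, third ed., Cambridge University Press, 1990.

\bibitem[Kum97]{Kumar}
N.~Mohan Kumar, \textit{Construction of rank two vector bundles on $\bP^4$ in positive characteristic}, Invent. Math. \textbf{130} (1997), 277--286.

\bibitem[KPR02]{KPR}
N.~Mohan Kumar, C.~Peterson and A.~P.~Rao, \textit{Construction of low rank vector bundles on $\bP^4$ and $\bP^5$}, J. Algebraic Geom. \textbf{11} (2002), 203--217.

\bibitem[Mil80]{Milne}
J.~S.~Milne, \textit{\'Etale cohomology}, Princeton University Press, 1980.

\bibitem[PK83]{PK}
D.~H.~Peterson and V.~G.~Kac, \textit{Infinite flag varieties and conjugacy theorems}, Proc. Nat. Acad. Sci. U.S.A. \textbf{80} (1983), 1778--1782.

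\bibitem[Tan76]{Tango}
H.~Tango, \textit{On morphisms from projective space $\bP^n$ to the Grassmann variety $\mathrm{Gr}(n,d)$}, J. Math. Kyoto Univ. \textbf{16} (1976), 201--207.

\bibitem[Zak93]{Zak}
F.~L.~Zak, \textit{Tangents and secants of algebraic varieties}, Transl. Math. Monogr. \textbf{127}, Amer. Math. Soc., 1993.

\end{thebibliography}

\end{document}
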